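\documentclass[a4paper,11pt]{amsart}
\usepackage{amsmath,amssymb}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem*{conjecture}{Conjecture}
\theoremstyle{definition}
\newtheorem*{definition}{Definition}

\newcommand{\C}{\mathbb C}
\newcommand{\kk}{\Bbbk}
\newcommand{\cO}{\mathcal O}
\newcommand{\p}{\mathfrak p}
\newcommand{\vol}{\operatorname{vol}}
\newcommand{\ord}{\operatorname{ord}}
\newcommand{\mumax}{\mu_{\max}}

\begin{document}
\title{The second main theorem up to foliations, and applications}
\author{Claude}
\date{Autonomous unpublished manuscript}
\subjclass[2020]{Primary 32H30; Secondary 32Q45, 32M25, 12H05}

\begin{abstract}
Let $D$ be a simple normal crossing divisor in a projective manifold $X$ of any dimension. We prove the second main theorem conjectured by Griffiths and Vojta, with truncation at level one, for all entire curves except those tangent to one of finitely many algebraic foliations on subvarieties of the Demailly--Semple tower. The leaves of these foliations project locally onto submanifolds of positive codimension in $X$. An analogous inequality holds for algebraic curves. This reduces the Green--Griffiths--Lang conjecture, including its logarithmic and orbifold forms, to a problem on foliations. We solve that problem for uniformly recurrent Brody curves: the Zariski closure of such a curve has Kodaira dimension at most zero.
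\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

Green and Griffiths \cite{GG80} proved that the entire curves of a surface of general type satisfy an algebraic differential equation. Diverio \cite{Div09} applied holomorphic Morse inequalities on the tower of projectivized jet bundles, and obtained invariant equations under inequalities between Chern numbers. Demailly \cite{Dem11} then found equations on every manifold of general type; an algebraic proof is due to Cadorel \cite{Cad26}. These works aim at the following conjecture, see \cite{Voj11}. Here and below $X$ is a complex projective manifold of dimension $n$, $D$ is a simple normal crossing divisor, possibly zero, and $A$ is an ample divisor.

\begin{conjecture}[Griffiths, Vojta]
For every $\varepsilon>0$ there is a proper algebraic subset of $X$ such that every non-constant entire curve $f\colon\C\to X$ not contained in it satisfies
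\begin{equation}\label{smt}
T_f(r,K_X+D)\le N^{(1)}_f(r,D)+\varepsilon\,T_f(r,A)
\end{equation}
for all $r$ outside a set of finite Lebesgue measure.
\end{conjecture}

As usual, $T_f$ is the characteristic function and $N^{(1)}_f$ counts the points of $f^{-1}(D)$ without multiplicity. For $D=0$ and $K_X$ big, one gets the Green--Griffiths--Lang conjecture.

In arbitrary dimension, second main theorems with truncation at level one are known for semi-abelian varieties \cite{NWY08} and, with a non-optimal left-hand side, for generic hypersurfaces of large degree \cite{HVX19}. The hyperbolicity theorems for generic hypersurfaces, such as \cite{Bro17,GHX26}, rely on moving the hypersurface. On a fixed manifold the method of jets meets two obstacles. First, for $n\ge3$ the solutions of one differential equation may still depend on arbitrary functions, and the induction of \cite{Dem15} which produces further equations assumes that $X$ is ``strongly of general type''. Second, truncation is a problem in itself: some orbifolds of general type have no orbifold jet differentials at all \cite{CDR20}.

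\subsection{Main ideas and statement of the results}

We overcome both obstacles, at the price of allowing the exceptional subvarieties to be transcendental. Let $X_k\to X$ be the Demailly--Semple tower and $f_{[k]}$ the lifting of a curve $f$ to $X_k$.

\begin{definition}
A \emph{thin foliation} over $X$ consists of a smooth locally closed algebraic subvariety $Z\subset X_k$, for some $k\ge0$, and an integrable algebraic subbundle $\mathcal G\subset T_Z$ such that the projection $\mathcal G\to T_X$ has constant rank less than $n$. A non-constant curve $f$ is \emph{tangent} to it if, outside a discrete set, $f_{[k]}$ lies in $Z$ and is tangent to $\mathcal G$.
\end{definition}

Small pieces of leaves of $\mathcal G$ thus project onto submanifolds of positive codimension in $X$, and these depend on finitely many parameters. The strata of a proper algebraic subset of $X$ are examples, with $k=0$ and $\mathcal G=T_Z$.

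\begin{theorem}\label{main}
For every $\varepsilon>0$ there are finitely many thin foliations over $X$ and a constant $c$ with the following properties.
\begin{itemize}
\item[(i)] Every non-constant entire curve tangent to none of them satisfies \eqref{smt} outside a set of finite Lebesgue measure.
\item[(ii)] Every non-constant morphism $f\colon C\to X$ from a smooth projective curve, tangent to none of them, satisfies
$$
\deg f^*(K_X+D)\le\#f^{-1}(D)+\varepsilon\deg f^*A+c\,(g(C)+1).
$$
\end{itemize}
\end{theorem}

Write $D=\sum D_i$ and let $\Delta=\sum(1-1/m_i)D_i$, with rational or infinite $m_i\ge1$. An orbifold entire curve is a non-constant entire curve, not contained in $D$, which meets each $D_i$ only with multiplicities at least $m_i$.

\begin{corollary}\label{orb}
If $K_X+\Delta$ is big, there are finitely many thin foliations such that every orbifold entire curve is tangent to one of them. In particular, all these curves satisfy a common non-trivial algebraic differential equation.
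\end{corollary}

For compact surfaces this amounts to the theorem of Green and Griffiths. To our knowledge, the first assertion is new for $n\ge3$ even when $\Delta=0$, and the second is new for general orbifolds of dimension at least two.

We do not prove the conjecture itself: it remains to treat the curves tangent to a thin foliation, as McQuillan \cite{McQ98} did for foliations on surfaces of general type. We can do this for one natural class of curves. A Brody curve, that is an entire curve with bounded derivative, is \emph{uniformly recurrent} if the closure of the set of its translates is a minimal set for the action of $\C$. It is \emph{non-degenerate} \cite{MT15} if no limit of its translates is constant.

\begin{theorem}\label{brody}
Let $Y$ be a desingularization of the Zariski closure of a non-constant uniformly recurrent Brody curve in projective space. Then every invertible subsheaf $\mathcal L$ of a tensor power of $\Omega^1_Y$ has $h^0(Y,\mathcal L)\le1$. In particular, $\kappa(Y)\le0$.
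\end{theorem}

Lang conjectured that a projective manifold is hyperbolic if all its subvarieties are of general type. We obtain the following part of this.

\begin{corollary}\label{lang}
If all subvarieties of $X$, including $X$, are of general type, then $X$ contains no non-degenerate Brody curve. If moreover $X$ has a hermitian metric of semi-negative holomorphic sectional curvature, then $X$ is Kobayashi hyperbolic.
\end{corollary}

The proof goes as follows. A sequence of curves violating \eqref{smt} has as limit a differential field $K$ with a product formula. Subspaces of the space $\Omega$ of K\"ahler differentials of $K$ then have a degree, and the cotangent space of $X$ has positive degree. We show that the positive part of $\Omega$ is finite dimensional (Theorem \ref{pos}), and this produces the foliation.

Two estimates are needed. The first (\S\ref{morse}) says that the differentials added at each high level of the tower have total degree at most zero. As in \cite{Dem11}, it comes from Morse inequalities and the divergence of the harmonic series. We prove it one level at a time, by a Laplace transform of the volume function, so that singularities of the differential equations play no role. The second (\S\ref{alg}) allows us to discard the negative directions, which could otherwise compensate for the positive ones. It adapts to infinite dimension the algebraicity argument of Bost \cite{Bos01}, Bogomolov--McQuillan \cite{BM16} and Campana--P\u aun \cite{CP19}.

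Fields with a measured product formula come from \cite{Gub97,BDHS24,CM20}. Our seminorms on $\Omega$ are a variant of those of Temkin \cite{Tem16}.

\section{Projectivized jet bundles and differential fields}\label{jets}

Fix a countable algebraically closed field $\kk\subset\C$ over which all our data are defined. All fields below contain $\kk$, and all derivations and valuations are trivial on it.

Recall from \cite{Dem97} the tower $(X_k,V_k)$, with $(X_0,V_0)=(X,T_X)$ and $X_k=P(V_{k-1})$. Over an open set with \'etale coordinates $x_1,\dots,x_n$, the $k$-jets of graphs over the $x_1$-axis form a dense open subset of $X_k$. Its fibre coordinates are the $d^jx_i/dx_1^j$, for $i\ge2$ and $1\le j\le k$.

For an affine open set $U\subset X$, let $\kk\{U\}$ be the ring of differential polynomials on $U$, with derivation $\partial$. Let $f$ be a curve meeting $U$, with a non-constant meromorphic function $z$ on its source. Putting $\partial=d/dz$, the polynomials which vanish on $f$ form a prime differential ideal $\p_f$. By the Ritt--Raudenbush theorem \cite[Ch.~VII]{Kap57}, the radical differential ideals of $\kk\{U\}$ satisfy the ascending chain condition, and each is a finite intersection of prime differential ideals.

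Let $(K,\partial)$ be a finitely generated differential field and $\Omega=\Omega_{K/\kk}$. For a subfield $F$, let $\Omega_F\subset\Omega$ be the $K$-span of $dF$. We write $\theta(\delta)$ for the value of a form on a derivation. The Lie derivative
$$
\partial(a\,dg)=\partial a\,dg+a\,d\partial g
$$
makes $\Omega$ a finitely generated module over the ring of operators $K[\partial]$, which is a left and right principal ideal domain. The \emph{torsion} submodule $\Theta$ consists of the forms whose successive derivatives span a finite dimensional space. It is finite dimensional, and $\Omega/\Theta$ is free.

The next lemma rests on the integrability of torsion, a fact familiar in control theory \cite{AMP95}.

\begin{lemma}\label{descent}
Let $\p\subset\kk\{U\}$ be a prime differential ideal with residue field $K$. Suppose that $\kk(X)\subset K$, that $\partial\kk(X)\ne0$, and that $\Omega_{\kk(X)}$ contains a torsion form $\theta\neq0$ with $\theta(\partial)=0$. Then there are $q\notin\p$ and a thin foliation to which every curve with $\p\subset\p_f$ and $q\notin\p_f$ is tangent.
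\end{lemma}

\begin{proof}
Choose $x\in\kk(X)$ with $\partial x\ne0$ and put $\nabla=(\partial x)^{-1}\partial$. Let $F_k$ be the field generated by the $\nabla^j\kk(X)$ with $j\le k$, and $F=\bigcup F_k$. Then $F_k$ is the function field of a subvariety $Z_k\subset X_k$.

As an $F[\nabla]$-module, $\Omega_{F/\kk}=F\,dx\oplus\mathcal C$, where $\mathcal C$ consists of the forms vanishing on $\nabla$. Let $T$ be the torsion of $\mathcal C$. The module $M=\mathcal C/T$ is free, hence so is $K\otimes_FM$ over $K[\nabla]$. On forms vanishing on $\partial$, the Lie derivatives satisfy $\partial=(\partial x)\nabla$. Therefore $\theta\in K\otimes_FT$, and by linear algebra $T$ contains a non-zero form in the $F$-span of $d\kk(X)$.

The map $T\to\Lambda^2(\Omega_{F/\kk}/T)=M\oplus\Lambda^2M$ induced by $d$ is $F[\nabla]$-linear. Its target has no torsion. Indeed, if $(e_a)$ is a basis of $M$ and $\nabla^ie_a\otimes\nabla^je_b$ is given degree $i+j$, then $\nabla$ raises the degree of every non-zero element of $M\otimes_FM$. So the map vanishes, and $T$ is integrable.

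For large $k$, a basis of $T$ consists of rational forms on $Z_k$. They define a thin foliation on a dense open subset $Z\subset Z_k$, and they vanish on $\partial$. It remains to choose $q$ so that $q\notin\p_f$ forces $x\circ f$ to be non-constant and $f_{[k]}$ to meet $Z$.
\end{proof}

\section{Nevanlinna fields and their differentials}

\begin{definition}
A \emph{Nevanlinna field} is a finitely generated differential field $(K,\partial)$, together with a family of real valuations $v$ indexed by a $\sigma$-finite measure space $(S,\nu)$, such that:
\begin{itemize}
\item[(N1)] for $g\in K^*$, the function $v\mapsto v(g)$ is integrable, with integral zero;
\item[(N2)] every valuation ring $\cO_v$ is stable under $\partial$.
\end{itemize}
\end{definition}

These axioms will come from Jensen's formula and from the lemma on the logarithmic derivative. Note that $K$ is countable. We put $|g|_v=e^{-v(g)}$ and denote the completion by $K_v$.

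\begin{lemma}\label{types}
Each $v$ is of one of two types. Either $|\partial g|_v\le|g|_v$ for all $g$, and we call $v$ \emph{infinite}; or $K_v=\kappa((t))$ with $\partial=d/dt$, and we call $v$ \emph{finite}.
\end{lemma}

\begin{proof}
Let $\mathfrak m$ be the maximal ideal of $\cO_v$. If $\partial g$ is a unit for some $g\in\mathfrak m$, then $g\notin\mathfrak m^2$, so $v$ is discrete with uniformizer $g$. Taylor's expansion $h\mapsto\sum(\partial^jh\bmod\mathfrak m)\,t^j/j!$ then identifies $K_v$ with $\kappa((t))$.

Otherwise $\partial\mathfrak m\subset\mathfrak m$, which gives the first alternative if $v$ is discrete or trivial. If the value group is dense, then for any $\eta>0$ every $g\neq0$ is a product of integral powers of elements $h$ with $0\le v(h)<\eta$. Hence $v(\partial g/g)>-\eta$.
\end{proof}

\subsection{Seminorms}

All seminorms are ultrametric. Put
$$
\|g\|_v=\max(|g|_v,|\partial g|_v),\qquad
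|\theta|_v=\inf\Bigl\{\max_i|a_i|_v\|g_i\|_v\;:\;\theta=\sum a_i\,dg_i\Bigr\}.
$$
If $v$ is infinite, then $\|g\|_v=|g|_v$ and $|\partial\theta|_v\le|\theta|_v$. If $v$ is finite, then $\|g\|_v$ equals $1$ for units and $|g/t|_v$ otherwise. In this case the seminorm takes its values in $|K|_v$, and its unit ball is $\cO_v\,d\cO_v$, which is stable under $\partial$.

Subspaces and quotients carry the induced seminorms. A \emph{contraction} is a $K$-linear map which increases none of them. We have just seen that
\begin{equation}\label{contr}
\text{a $K$-linear map induced by a power of $\partial$ is a contraction.}
\end{equation}

Call a derivation $\delta$, with values in a valued extension of $(K,v)$, \emph{bounded} if $|\delta g|\le\|g\|_v$ for all $g$. Bounded derivations $K\to K_v$ extend to $K_v$ and preserve its valuation ring. For finite $v$, this last property characterizes them. In both cases, their commutators are bounded.

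We shall use two forms of the Hahn--Banach theorem \cite[Ch.~3--4]{vR78}. A linear form with values in a spherically complete field extends without increase of norm. On a space of countable dimension over any complete field, it extends with an arbitrarily small increase.

\begin{lemma}\label{restr}
For a subfield $F\subset K$ and $\theta\in\Omega_F$, the infimum defining $|\theta|_v$ may be taken over expressions with all $g_i\in F$.
\end{lemma}

\begin{proof}
By the Hahn--Banach theorem, it suffices to extend a bounded derivation $\delta$ of $F$ to a bounded derivation of $K$.

Let $v$ be infinite, and take values in a spherically complete, algebraically closed extension $\mathbb K$ of $K$. Extend $\delta$ to a maximal subfield $F'\subset\mathbb K$ subject to $|\delta g|\le|g|$. Then $F'$ is complete. The residue characteristic is zero, so any non-trivial finite extension of $F'$ contains a non-trivial extension $F'(a)$ of one of two kinds. Either $a$ is a unit whose minimal polynomial has irreducible reduction, or $a^e\in F'$, where $e$ is the order of $v(a)$ modulo $v(F'^*)$. In both cases $|\delta a|\le|a|$, and the powers of $a$ give an orthogonal basis, against maximality. So $F'$ is algebraically closed. If $x\in\mathbb K\setminus F'$, the balls of centre $\delta a$ and radius $|x-a|$, for $a\in F'$, meet pairwise. Choose $\delta x$ in their intersection. The bound holds for all $x-a$, hence on $F'(x)$. Thus $F'=\mathbb K$.

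Let $v$ be finite, and take values in $K'=\bar\kappa((t))$, with valuation ring $\cO'$. Suppose that $v$ is non-trivial on $F$, with completion $\kappa_F((\varpi))$. Extend $\kappa_F$ to a coefficient field $\kappa'$ of $K'$, and write $K'=\kappa'((\pi))$ with $\pi^e=\varpi$. Extend $\delta|_{\kappa_F}$ to a derivation $\kappa'\to\cO'$. Put $\delta\pi=\pi\,\delta\varpi/(e\varpi)$, which lies in $\cO'$, and differentiate series term by term. The resulting derivation extends $\delta$ and preserves $\cO'$, so it is bounded. If $v$ is trivial on $F$, do the same with $\kappa_F=F$, $\pi=t$ and $\delta\pi=0$.
\end{proof}

\subsection{Degrees}

Let $E$ be a finite dimensional subquotient of $\Omega$, with basis $e_1,\dots,e_s$. Using the determinant seminorms, put
$$
\deg E=-\int_S\log|e_1\wedge\dots\wedge e_s|_v\,d\nu\in(-\infty,+\infty].
$$
The seminorms are measurable in $v$, being countable infima, and each $\log^+|e_i|_v$ is integrable. By (N1), the degree does not depend on the basis. We use the same definition for any family of seminorms with these two properties.

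The \emph{slope} of $E\neq0$ is $\deg E/\dim E$. For a space $M$ of any dimension, $\mumax(M)$ is the supremum of the slopes of its non-zero finite dimensional subspaces. Determinant seminorms are multiplicative in exact sequences \cite[Ch.~1]{CM20}, so the degree is additive. A bijective contraction does not decrease the degree.

If $\deg E<\infty$, almost all the seminorms are norms on $E\otimes K_v$, and Cramer's rule gives integrable bounds for the dual norms. So $E$ is an adelic vector bundle in the sense of \cite{CM20}. As the characteristic is zero and there are no archimedean places, the tensor product theorem \cite[Cor.~5.6.2]{CM20}, applied to the duals, gives
\begin{equation}\label{tensor}
\mumax(E^{\otimes j})\le j\,\mumax(E).
\end{equation}

\section{Morse inequalities for jets}\label{morse}

In this section and the next, $K$ is a Nevanlinna field. Let $K_0\subset K$ be a finitely generated subfield and $y_1,\dots,y_r\in K_0$. Assume that
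\begin{itemize}
\item[(H)] the $\partial^jy_l$, $j\ge1$, are algebraically independent over $K_0$, and for every $g\in K_0$ one has $\partial g=\sigma_0(g)+\sum_{l=1}^r\sigma_l(g)\,\partial y_l$ with all $\sigma_l(g)\in K_0$.
\end{itemize}
The $\sigma_l$ are derivations of $K_0$. Put $\sigma=(\sigma_1,\dots,\sigma_r)$. Let $W^\flat$ be the space $K^r$, with the largest seminorms such that $|\sigma(g)|_v\le1$ for all $g\in K_0\cap\cO_v$.

\begin{proposition}\label{key}
One has $\deg W^\flat\le0$.
\end{proposition}

We need the following facts on volumes of divisors on a projective variety of dimension $N$, see \cite[\S\S2.2 and 11.4]{Laz04}. The volume is locally Lipschitz on the N\'eron--Severi space, and $\vol^{1/N}$ is concave on the big cone. If $L$ is big, there are ample $\mathbb Q$-divisors $\Gamma$ on modifications, with $L-\Gamma$ big and $\Gamma^N$ arbitrarily close to $\vol(L)$ (Fujita approximation). Finally, for nef $\Gamma$ and $M$, the algebraic Morse inequality reads
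\begin{equation}\label{siu}
\vol(\Gamma-M)\ge\Gamma^N-N\,\Gamma^{N-1}\cdot M.
\end{equation}

\subsection{A tower of models}

We may assume $r\ge1$. Choose generators $g_0=1,g_1,\dots,g_s$ of $K_0$. For each $v$, let $g_e$ be one of largest absolute value, and consider the norm on $K^r$ whose unit ball is spanned by the $\sigma(g_i/g_e)$. If the $g_i$ are the squarefree monomials in the first $m$ elements of an enumeration of $K_0^*$, these norms decrease to the seminorms of $W^\flat$ as $m\to\infty$. By monotone convergence, it suffices to show that the degree $\delta$ defined by a fixed system $(g_i)$ is at most zero.

Put $\rho=r+1$ and $\gamma_i=(g_i,\sigma(g_i))\in K_0^\rho$. Choose a smooth projective model $Z$ of $K_0$ on which the $g_i$ generate an invertible sheaf $\cO(B)$ and the $\gamma_i$ generate a locally free sheaf $Q$. The rank of $Q$ is $\rho$, and $M=c_1(Q)$ is nef.

For a divisor $F$ on $Z$, let $v(F)$ be the valuation of a local equation at the centre of $v$, and put $\alpha(F)=\int v(F)\,d\nu$. This functional vanishes on principal divisors and is non-negative on effective ones. It is therefore non-negative on ample divisors, hence zero on numerically trivial ones, and it defines a linear form on $N^1(Z)_{\mathbb R}$. The lattice spanned by the $\gamma_i/g_e$ is also spanned by $\gamma_e/g_e$ and the vectors $(0,\sigma(g_i/g_e))$. Hence
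$$
\delta=\alpha(M)-\rho\,\alpha(B).
$$

Now adjoin to $K$ a differential indeterminate $b$, and put
$$
u_j=\partial^jb/b,\qquad a_{ij}=\partial^j(bg_i)/b,\qquad
L_k=K_0(u_j,\partial^jy_l:1\le j\le k).
$$
Give weight $j$ to the $\rho$ variables $u_j,\partial^jy_1,\dots,\partial^jy_r$. Then $a_{ij}$ is a polynomial of weighted degree at most $j$. It is affine in the variables of weight $j$, with linear part $\gamma_i$. Its coefficients are obtained from $g_i$ by applying at most $j$ of the rational vector fields $\sigma_l$. They thus lie in $H^0(Z,jE+B)$ for a fixed effective divisor $E$.

Choose smooth projective models $\dots\to Z_1\to Z_0=Z$ of the fields $L_k$ so that the fractional ideal on $Z_k$ generated by $1$ and the $(a_{ij}\cO(-B))^{k!/j}$, $1\le j\le k$, is invertible. Write this ideal as $\cO(k!\,U_k)$. Omitting pull-backs, we have $0=U_0\le U_1\le\cdots$, and $a_{ik}$ is a section of $kU_k+B$. For a valuation $w$ of $L_k$,
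\begin{equation}\label{wU}
w(U_k)=\max_{i,\ 1\le j\le k}\Bigl(\frac{-w(a_{ij})-w(B)}{j}\Bigr)^+.
\end{equation}
Let $n_k=\dim Z_k=n_0+k\rho$. For $x\ge0$ and $F\in N^1(Z)_{\mathbb R}$, put
$$
\Phi_k(x,F)=\vol(xU_k+F)/n_k!.
$$

\subsection{Two estimates of the volume}

\begin{lemma}\label{upper}
One has $\Phi_k(x,F)=0$ if $\alpha(F)<0$, and in all cases
$$
\Phi_k(x,F)\le\frac{x^{k\rho}}{(k\rho)!\,(k!)^\rho}\,\frac{\vol_Z(xE+F)}{n_0!}.
$$
\end{lemma}

\begin{proof}
By continuity, we may take $x$ and $F$ rational. Let $R\ne0$ be a section of $m(xU_k+F)$. Apply \eqref{wU} to the valuations given by irreducible polynomials over $K_0$, by the weighted degree, and by the prime divisors of $Z$. This shows that $R$ is a polynomial of weighted degree at most $mx$, with coefficients in $H^0(Z,m(xE+F))$. Counting monomials gives the inequality.

View $R$ as a polynomial in $u_1,\dots,u_k$ over $K$. Let $q\in K^*$ be its leading coefficient for the lexicographic order with $u_k>\dots>u_1$. Given $v\in S$, put $u_j'=\partial^j(bg_e)/(bg_e)$. Since $u_j'-u_j$ is a linear combination of $1,u_1,\dots,u_{j-1}$, the leading coefficient in the variables $u'_j$ is still $q$. Let $w$ be the Gauss extension of $v$ in these variables. By (N2),
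$$
a_{ij}/g_e=\sum_h\binom jh\partial^h(g_i/g_e)\,u'_{j-h}
$$
is $w$-integral, so $w(U_k)=0$. Thus $v(q)\ge w(R)\ge-m\,v(F)$. Integration over $S$ gives $\alpha(F)\ge0$.
\end{proof}

Let $\Phi_k'$ be the left derivative of $\Phi_k$ in the direction $M$ where $\Phi_k>0$, and zero elsewhere.

\begin{lemma}\label{step}
For $k\ge1$,
$$
\Phi_k(x,F)\ge\int_0^{x/k}\Bigl(\frac{l^{\rho-1}}{(\rho-1)!}\,\Phi_{k-1}+\frac{l^\rho}{\rho!}\,\Phi'_{k-1}\Bigr)(x-lk,\,F-lB)\,dl.
$$
\end{lemma}

\begin{proof}
Take a rational $x'>x$ and a $\mathbb Q$-divisor $F'$ with $F'-F$ ample. By continuity, it is enough to bound $\Phi_k(x',F')$ below by the same integral. Let $m$ tend to infinity through the factorials. Filter $H^0(m(x'U_k+F'))$ by the degree $d$ in the variables of weight $k$, and let $G_{m,d}$ be the graded pieces.

Put $N=n_{k-1}$. Fix $l\in(0,x/k)$ such that $L=(x-lk)U_{k-1}+F-lB$ is big. Take a Fujita approximation $\Gamma$ of $L$ on a modification $Z'$ of $Z_{k-1}$, and let $d=\lfloor lm\rfloor$. For large $m$, the divisor
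$$
m(x'U_{k-1}+F')-d(kU_{k-1}+B)-m\Gamma
$$
has a non-zero section, since its class divided by $m$ tends to a big class. Multiply this section by $H^0(m\Gamma)$ and by the monomials of degree $d$ in $a_{0k},\dots,a_{sk}$. The products are sections of $m(x'U_k+F')$, and their leading parts are obtained by replacing $a_{ik}$ with $\gamma_i$.

Let $\mathbb P(Q)\subset Z'\times\mathbb P^s$ be the bundle of rank one quotients of $Q$, and $\xi$ the hyperplane class. We have shown that $\dim G_{m,d}$ is at least the rank of the restriction of $H^0(Z'\times\mathbb P^s,m\Gamma+d\xi)$ to $\mathbb P(Q)$. This restriction is surjective for large $m$, by Serre's vanishing theorem. As $\Gamma$ and $\xi$ are nef,
$$
\liminf_m\frac{\dim G_{m,\lfloor lm\rfloor}}{m^{N+\rho-1}}
\ge\frac{(\Gamma+l\xi)^{N+\rho-1}}{(N+\rho-1)!}
\ge\frac{l^{\rho-1}}{(\rho-1)!}\frac{\Gamma^N}{N!}+\frac{l^\rho}{\rho!}\frac{N\,\Gamma^{N-1}\cdot M}{N!}.
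$$
By \eqref{siu}, $N\,\Gamma^{N-1}\cdot M\ge(\Gamma^N-\vol(L-tM))/t$ for $t>0$. Let first $\Gamma^N\to\vol(L)$ and then $t\to0$. The lower limit is therefore at least the integrand in the statement. Summing over $d$ and applying Fatou's lemma ends the proof.
\end{proof}

\subsection{Proof of Proposition \ref{key}}

Suppose that $\delta>0$, so that $\alpha(M)>0$. Let $\beta$ be the degree with respect to an ample divisor on $Z$. Fix $\lambda>0$. For a large integer $k$, put $\ell=\alpha+\beta/k$ and
$$
I_j=\int_0^\infty\!\!\int_{N^1(Z)_{\mathbb R}}\Phi_j(x,F)\,e^{-\lambda x-\ell(F)}\,dF\,dx,\qquad 0\le j\le k.
$$
The positive constants $c_i$ below may depend on $\lambda$, but not on $k$.

On each line of direction $M$, the function $\Phi_j$ is non-decreasing, locally Lipschitz, and zero near $-\infty$. Hence replacing $\Phi_j$ with $\Phi_j'$ multiplies $I_j$ by $\ell(M)$. The right-hand side in Lemma \ref{step} is a convolution, and we get
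$$
I_j\ge\frac{I_{j-1}}{(\lambda j+\ell(B))^\rho}\Bigl(1+\frac{\ell(M)}{\lambda j+\ell(B)}\Bigr).
$$
Now $I_0\ge c_1$ and $\ell(M)-\rho\,\ell(B)=\delta+O(1/k)$. Multiplying these inequalities gives
$$
I_k\ge c_2\,(\lambda^kk!)^{-\rho}\,k^{\delta/\lambda}.
$$

On the other hand, Lemma \ref{upper} shows that $e^{-\ell(F)}\le e^{-\beta(F)/k}$ wherever $\Phi_k\neq0$. The integral of $\vol_Z(F)e^{-\beta(F)}$ is finite, because $\beta$ is positive on non-zero pseudo-effective classes. Let $p$ be the Picard number of $Z$. The same lemma and homogeneity give
$$
I_k\le c_3\,k^{n_0+p}\,(k!)^{-\rho}\bigl(\lambda-\beta(E)/k\bigr)^{-k\rho-1}
\le c_4\,(\lambda^kk!)^{-\rho}\,k^{n_0+p}.
$$
Thus $\delta/\lambda\le n_0+p$, which is false for small $\lambda$.\qed

\section{The positive part of the differentials}\label{alg}

For $a\in\mathbb R$, call a finite dimensional space \emph{$a$-positive} if all its non-zero quotients have slope greater than $a$. This property is preserved by extensions and by images under contractions. A contraction from an $a$-positive space to a space with $\mumax\le a$ is zero. A subspace $N\subset\Omega$ is \emph{integrable} if $dN\subset N\wedge\Omega$.

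\begin{theorem}\label{pos}
There is a finite dimensional $0$-positive subspace $P\subset\Omega$, possibly zero, such that $\mumax(\Omega/P)\le0$. It is integrable and stable under $\partial$, and $\theta(\partial)=0$ for all $\theta\in P$.
\end{theorem}

\subsection{The slope filtration}

If $E,E'\subset\Omega$ are $a$-positive, so is $E+E'$, and by \eqref{contr} so is $E+\partial E$. The union $N_a$ of all $a$-positive subspaces is therefore a $K[\partial]$-submodule of $\Omega$.

\begin{lemma}\label{filtration}
One has $\mumax(\Omega/N_a)\le a$. If $a\le0$, then $N_a$ is integrable. If $a<0$, then $N_a=\Omega_L$ for a finitely generated differential subfield $L\subset K$.
\end{lemma}

\begin{proof}
Write $N=N_a$ as an increasing union of $a$-positive spaces $E_i$. Suppose that $F\subset\Omega$ is finite dimensional and maps isomorphically onto a subspace of $\Omega/N$ of slope greater than $a$. By monotone convergence, $(F+E_i)/E_i$ has slope greater than $a$ for some $i$. A non-zero subspace of it of least dimension with this property is $a$-positive. Its preimage in $\Omega$ is $a$-positive and not contained in $N$. This contradiction proves the first assertion.

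Let $\mathcal D_v$ be the set of bounded derivations $K\to K_v$ which vanish on $N$. If $Q\subset\Omega/N$ is finite dimensional and $\tau\in Q^{\otimes j}$, the Hahn--Banach theorem gives
\begin{equation}\label{dual}
|\tau|_v=\sup\{|\tau(\delta_1,\dots,\delta_j)|_v:\delta_1,\dots,\delta_j\in\mathcal D_v\}.
\end{equation}
For $\theta\in N$ and $\delta,\delta'\in\mathcal D_v$, we have $d\theta(\delta,\delta')=-\theta([\delta,\delta'])$. Hence $\theta\mapsto d\theta\bmod N$ is a contraction from $E_i$ to some $Q^{\otimes2}$. If $a\le0$, then $\mumax(Q^{\otimes2})\le2a\le a$ by \eqref{tensor}, so this map is zero. Thus $N$ is integrable, and the derivations of $K$ which vanish on $N$ form a Lie algebra $\mathfrak g$.

Now let $a<0$, and consider the differential subfield $L=\{g:dg\in N\}$. Take $g_0=1$ and any $g_1,\dots,g_s\in K$. Let $Q$ be the span of the $dg_i$ in $\Omega/N$, and $p=\dim Q$. We claim that
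\begin{equation}\label{trdeg}
\operatorname{trdeg}_LL(g_1,\dots,g_s)\le p.
\end{equation}
The claim says that the span of the $dg_i$ in $\Omega/\Omega_L$ injects into $\Omega/N$, so it implies $N=\Omega_L$. As $N$ is finitely generated over $K[\partial]$, we may then replace $L$ with a finitely generated differential subfield.

To prove the claim, choose a basis $dx_1,\dots,dx_p$ of $Q$, and $\xi_i\in\mathfrak g$ with $\xi_ix_j=\delta_{ij}$. Let $K'$ be the field of all $g$ whose differential lies in $Q$ modulo $N$. It is the common kernel of those elements of $\mathfrak g$ which kill $x_1,\dots,x_p$. These elements include the $[\xi_i,\xi_j]$, and their set is stable under bracket with each $\xi_i$. Hence the $\xi_i$ preserve $K'$ and commute on it. Their common constants in $K'$ form the field $L$.

Let $V$ be the space of polynomials $R=\sum c_\mu Y^\mu$ of degree at most $m$ in $s$ variables over $K$. Give it the norms $H_v^m\max|c_\mu|_v$, where $H_v=\max_i|g_i|_v$. Every quotient of $V$ has slope at least $-mh$, where $h=\int\log H_v\,d\nu$. Put
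$$
V^j=\Bigl\{R:\sum c_\mu\,\xi^I(g^\mu)=0\ \text{ for all multi-indices with }|I|<j\Bigr\}.
$$
The derivatives of order $j$ define an injection $s_j\colon V^j/V^{j+1}\to Q^{\otimes j}$, whose image consists of symmetric tensors. On $K'$, every $\delta\in\mathcal D_v$ equals $\sum(\delta x_i)\xi_i$. So if $|g_e|_v=H_v$ and $R\in V^j$, Leibniz's rule gives
$$
s_j(R)(\delta_1,\dots,\delta_j)=g_e^m\sum c_\mu\,\delta_1\cdots\delta_j(g^\mu/g_e^m).
$$
By \eqref{dual}, $s_j$ is a contraction. Put $d_j=\dim V^j/V^{j+1}$ and $d=\sum d_j$. Additivity of the degree and \eqref{tensor} give $-mhd\le a\sum jd_j$. Thus at least half of $d$ comes from indices $j\le2mh/|a|$, and
$$
d\le2(1+2mh/|a|)^p.
$$
By the Wronskian criterion for commuting derivations, $d$ is the dimension over $L$ of the span of the $g^\mu$ with $|\mu|\le m$. Letting $m\to\infty$ proves \eqref{trdeg}.
\end{proof}

\subsection{Degrees along the tower}

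Let $L\subset K$ be the differential field generated by $g_1,\dots,g_s$, and $L_j$ the field generated by their derivatives of order at most $j$. Let $r$ be the rank of $\Omega_L$ over $K[\partial]$, and $E_j$ the image of $\Omega_{L_j}$ in $\Omega/\Theta$.

\begin{lemma}\label{bounded}
One has $\dim E_j=rj+O(1)$. There is a constant $C\ge0$ such that, for all $j$, $\deg E_j\le C$ and every non-zero quotient of $E_j$ has slope at least $-C$.
\end{lemma}

\begin{proof}
Filter $\Omega_{L_j}$ by adding the forms $d\partial^ig_l$ one at a time, in order of increasing $i$. By \eqref{contr}, each graded piece is the image of one of the lines $K\,dg_l$ under a contraction. This gives the bound on quotients.

Put $W_j=\Omega_{L_j}/\Omega_{L_{j-1}}$. The maps $\partial\colon W_j\to W_{j+1}$ are surjective. So there is $j_0$ such that they are bijective for $j\ge j_0$, and then $\dim W_j=r$. This gives the dimension of $E_j$. We may also assume that $\Theta\cap\Omega_L\subset\Omega_{L_{j_0-1}}$.

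For $j\ge j_0$, choose $y_1,\dots,y_r\in L_j$ whose differentials give a basis of $W_j$. Then (H) holds for $K_0=L_j$. Indeed, the $d\partial^iy_l$ give a basis of $W_{j+i}$. Moreover, for $g\in L_j$ there is a relation $dg=\sum c_l\,dy_l+\sum c_i'\,dh_i$, with coefficients in $L_j$ and $h_i\in L_{j-1}$, which we can evaluate on $\partial$. This also shows that $\sigma(g)$ is the class of $dg$ in $W_j$. Write $W_j^\flat$ for $W_j$ with the seminorms of Proposition \ref{key}.

We claim that $\partial\colon W_j\to W_{j+1}^\flat$ is a contraction. By Lemma \ref{restr}, it suffices to check that $d\partial g$ has seminorm at most $\|g\|_v$ in $W_{j+1}^\flat$, for $g\in L_j^*$. If $|\partial g|_v\le|g|_v$, this follows from $d\partial g\equiv g\,d(\partial g/g)$ modulo $\Omega_{L_j}$. Otherwise $v$ is finite and $g$ has order $m\ne0$. Then $h=(\partial g)^m/g^{m-1}$ is a unit, and $d\partial g\equiv\partial g\cdot dh/(mh)$. This proves the claim. By Proposition \ref{key}, $\deg W_j\le0$ for $j\ge j_0$, and so $\deg E_j\le\deg E_{j_0}$.

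It remains to see that $\deg E_{j_0}$ is finite. Let $F^0=\Omega_{L_{j_0}}$, and let $F^i$ consist of the $\theta$ with $\theta,\dots,\partial^{i-1}\theta\in\Omega_{L_{j_0-1}}$. These subspaces decrease to $\Theta\cap\Omega_L$. The map $\partial^i$ is an injective contraction from $F^i/F^{i+1}$ to $W_{j_0}$, which has finite degree. Hence each $F^i/F^{i+1}$ has finite degree.
\end{proof}

\subsection{Proof of Theorem \ref{pos}}

Choose $a_0<0$ so that the rank $r$ of $N_a$ is constant for $a_0\le a<0$. Write $N_{a_0}=\Omega_L$ by Lemma \ref{filtration}, and apply Lemma \ref{bounded} to $L$.

Suppose that for some $b>0$ there is a $b$-positive subspace $F'\not\subset\Theta$. For $a_0\le a<0$, choose an $a$-positive subspace $F\supset F'$ containing $r$ elements independent over $K[\partial]$. Then $F\subset\Omega_{L_c}$ for some $c$. Let $F_j'\subset F_j\subset E_{j+c}$ be the images of $\sum_{i\le j}\partial^iF'$ and $\sum_{i\le j}\partial^iF$. The first is $b$-positive, of dimension greater than $j$. The second is $a$-positive, of dimension at least $rj$, hence of bounded codimension in $E_{j+c}$. Therefore
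$$
C\ge\deg E_{j+c}\ge bj+arj-O(1).
$$
This is absurd when $a$ is close to zero.

So $N_b\subset\Theta$ for all $b>0$. Since $\Theta$ is finite dimensional, $N_b$ is a fixed space $P$ for all small $b>0$. It is $0$-positive, and $\mumax(\Omega/P)\le0$ by Lemma \ref{filtration}. Hence $P=N_0$, which is integrable and stable under $\partial$. Finally, $\theta\mapsto\theta(\partial)$ is a contraction to the line $K$, which has degree zero. It therefore vanishes on $P$.\qed

\section{Proof of Theorem \ref{main}}

We include the strata of $D$ among the thin foliations, and consider only curves not contained in $D$. It suffices to treat the curves which meet a fixed affine open set $U$. On each algebraic curve $C$, choose a non-constant function $z$ of degree at most $g(C)+1$. The vector field $\partial=d/dz$ then has at most $4g(C)$ poles, counted with multiplicity.

Let $\mathcal E_c$ be the family of curves which violate (i), or violate (ii) with the constant $c$. Call a radical differential ideal $I\subset\kk\{U\}$ \emph{good} if, for some $c$, finitely many thin foliations account for all $f\in\mathcal E_c$ with $I\subset\p_f$. We must show that every $I$ is good.

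Suppose not. By the Ritt--Raudenbush theorem, there is an ideal $\p$ maximal among those which are not good, and it is prime. For $q\notin\p$, the radical differential ideal generated by $\p$ and $q$ is good. Since $\kk\{U\}$ is countable, there are thus $f_i\in\mathcal E_i$ with $\p\subset\p_{f_i}$, such that every $q\notin\p$ lies outside $\p_{f_i}$ for large $i$. We may assume that the $f_i$ are all entire or all algebraic.

Let $K$ be the residue field of $\p$. We have $\p\cap\kk[U]=0$, since otherwise all the curves concerned would lie in one proper algebraic subset. So $\kk(X)\subset K$, and $\partial\kk(X)\ne0$. Each $g\in K^*$ defines a non-zero meromorphic function $g(f_i)$ for large $i$.

\subsection{From curves to Nevanlinna fields}

We define measures $\nu_i$ on the space of functions $v\colon K^*\to\mathbb R$. We put $v(g)=0$ whenever $g(f_i)$ is zero or undefined.

If $f_i$ is algebraic, let $T_i=\deg f_i^*A$. To each point $x$ of its source attach the function $v(g)=\ord_xg(f_i)$, with mass $1/T_i$. Since $f_i\in\mathcal E_i$, we have $(g(C_i)+1)/T_i\to0$.

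If $f_i$ is entire, choose a radius $r_i>1$ at which \eqref{smt} fails, and let $T_i=T_{f_i}(r_i,A)$. To each $z$ with $|z|<r_i$ attach $v(g)=\ord_zg(f_i)$, with mass $\log(r_i/|z|)/T_i$, or $(\log r_i)/T_i$ if $z=0$. To the points of the circle $|z|=r_i$, with normalized Lebesgue measure, attach $v(g)=-\log|g(f_i)(z)|/T_i$.

For $h=g(f_i)$, the lemma on the logarithmic derivative gives
$$
T(r,h)\le C_g\,T_{f_i}(r,A),\qquad m(r,h'/h)=o(T_{f_i}(r,A))
$$
for large $r$ outside a set of finite measure, with $C_g$ independent of $i$. This includes rational $f_i$, for which $m(r,h'/h)$ is bounded. The radii where \eqref{smt} fails have infinite measure. We can therefore choose $r_i$ diagonally, so that for each fixed $g$ these estimates hold at $r_i$, with errors $o(T_i)$. We also make $T_i\to\infty$, and make the constants in Jensen's formula and in the first main theorem $o(T_i)$.

In both cases, $\int|v(g)|\,d\nu_i$ is bounded and $\int v(g)\,d\nu_i\to0$. Moreover, the integrals of the following functions tend to zero, whenever their arguments are non-zero:
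\begin{equation}\label{defects}
\begin{gathered}
|v(gh)-v(g)-v(h)|,\qquad\bigl(\min(v(g),v(h))-v(g+h)\bigr)^+,\\
|v(c)|\ \ (c\in\kk),\qquad\bigl(2\min(0,v(g))-v(\partial g)\bigr)^+.
\end{gathered}
\end{equation}

Choose $c_g>0$ so that $|v|=\sum_gc_g|v(g)|$ has bounded $\nu_i$-integrals. Push $|v|\,\nu_i$ forward by $v\mapsto v/|v|$ to the compact metrizable cube $\prod_g[-1/c_g,1/c_g]$. Passing to a subsequence, let $\nu$ be the weak limit. Then
\begin{equation}\label{limit}
\int\varphi\,d\nu=\lim_i\int\varphi\,d\nu_i
\end{equation}
for every continuous function $\varphi$ of finitely many coordinates which is positively homogeneous of degree one. In particular, the countably many functions \eqref{defects} vanish $\nu$-almost everywhere. After removing a null set, $K$ is a Nevanlinna field.

\subsection{End of the proof}

We show that $\deg\Omega_{\kk(X)}\ge\varepsilon$. Take a rational $n$-form $\omega\ne0$ on $X$, defined over $\kk$, and put $G=\operatorname{div}\omega+D$. Near the centre of $v$, write
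$$
\omega=h\,\frac{dx_1}{x_1}\wedge\dots\wedge\frac{dx_m}{x_m}\wedge dx_{m+1}\wedge\dots\wedge dx_n,
$$
where $x_1,\dots,x_m$ define the components of $D$ through the centre. Then $v(h)=v(G)$. If $v$ is infinite or $m=0$, we get $|\omega|_v\le|h|_v$. If $v$ is finite, with uniformizer $\pi$, each $dx_j/x_j$ is an integer multiple of $d\pi/\pi$ modulo the unit ball. The form $d\pi/\pi$ can occur only once in the product, so $|\omega|_v\le|h/\pi|_v$.

Let $x$ range over the local equations of the components of $D$ in a finite affine cover, omitting those with $\partial x=0$. Put
$$
\varphi(v)=\min\Bigl(v(D),\ \max_x\bigl(v(x)-v(\partial x)\bigr)^+\Bigr),
$$
an empty maximum being zero. Then $\varphi(v)=v(\pi)$ if $v$ is finite and $v(D)>0$, and $\varphi(v)=0$ otherwise. Hence
$$
\deg\Omega_{\kk(X)}\ge\int\bigl(v(G)-\varphi(v)\bigr)\,d\nu.
$$

If $\cO(B)$ is generated by rational functions $g_j$, then $v(B)=-\min_jv(g_j)$. Writing $G$ and $D$ as differences of such divisors, we see that \eqref{limit} applies to $v(G)$ and to $\varphi$. In the entire case, the first main theorem gives
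$$
T_i\int v(G)\,d\nu_i=T_{f_i}(r_i,K_X+D)+o(T_i).
$$
At an interior point $z$, we have $\varphi\le\min(1,\ord_zf_i^*D)$. On the circle, $\varphi$ is bounded above by the terms $\log^+|x(f_i)'/x(f_i)|/T_i$. Thus
$$
T_i\int\varphi\,d\nu_i\le N^{(1)}_{f_i}(r_i,D)+o(T_i).
$$
The algebraic case is the same, the poles of $\partial$ contributing $o(T_i)$. Since $f_i\in\mathcal E_i$, we obtain $\deg\Omega_{\kk(X)}\ge\varepsilon$.

By Theorem \ref{pos}, the contraction $\Omega_{\kk(X)}\to\Omega/P$ cannot be injective. A non-zero form in its kernel is torsion and vanishes on $\partial$. Lemma \ref{descent} gives $q\notin\p$ and one thin foliation which accounts for the curves with $\p\subset\p_f$ and $q\notin\p_f$. The curves with $q\in\p_f$ are accounted for by the maximality of $\p$. So $\p$ is good, a contradiction.\qed

\begin{proof}[Proof of Corollary \ref{orb}]
Write $K_X+\Delta\sim_{\mathbb Q}2\varepsilon A+E$, with $\varepsilon>0$ and $E$ effective. An orbifold curve satisfies
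$$
N_f^{(1)}(r,D)\le\sum T_f(r,D_i)/m_i+O(1).
$$
If it is not contained in $E$, it therefore violates \eqref{smt}, and Theorem \ref{main} applies.

Consider one of the thin foliations $(Z,\mathcal G)$, with $Z$ irreducible. If $Z$ is not dense in $X_k$, its closure gives a differential equation. Otherwise $\mathcal G$ does not contain $V_k$, whose iterated brackets span $T_{X_k}$ at a general point. Tangency to $\mathcal G$ is then a non-trivial equation of order $k+1$. Take the product of these equations.
\end{proof}

\subsection{A ``negative'' example}

The axioms (N1) and (N2) do not imply $P=0$. Take $K=\kk(C_1\times C_2)$ with $g(C_2)\ge2$, and let $\partial$ be a rational vector field on $C_1$. Let $S$ be the set of places of $K$ over $\kk(C_1)$, weighted by their degrees. Then $\Omega_{\kk(C_2)}$ has positive degree. It is also known that jet differentials cannot exclude the leaves of the natural foliations on Hilbert modular varieties \cite{DR15}. Removing the foliations thus requires further input. In the next section this input is the residue theorem.

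\section{Proof of Theorem \ref{brody}}

\subsection{Almost all singularities are apparent}

Let $K$ be a Nevanlinna field with $P\neq0$. Choose a basis $\theta_1,\dots,\theta_q$ of $P$ and put $\omega=\theta_1\wedge\dots\wedge\theta_q$. Then $\partial\omega=\chi\omega$ for some $\chi\in K$. This is Bott's connection on the determinant of the conormal bundle of the foliation.

\begin{proposition}\label{apparent}
For almost every finite $v$, there is $J\in K_v^*$ with $\partial J=\chi J$ and $|J|_v\le|\omega|_v$.
\end{proposition}

We use a lemma of Hurwitz \cite{Hur89}. Suppose that $y=\sum y_jt^j$, over a field of characteristic zero, satisfies a non-trivial algebraic differential equation. Put $\vartheta=t\,d/dt$. Then, for large $m$, the series $z=\sum_{j\ge1}y_{m+j}t^j$ satisfies
\begin{equation}\label{hurwitz}
a(\vartheta)z=t\,b(t,z,\vartheta z,\dots,\vartheta^ez),
\end{equation}
where $a,b$ are polynomials and $a(j)\ne0$ for all integers $j\ge1$. To see this, take an equation of least degree in the $\vartheta^iy$, and let $m_0$ be the least order of its partial derivatives along $y$. Expand it at the truncation of $y$ of degree $m$, and divide by $t^{m+m_0}$.

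\begin{proof}[Proof of Proposition \ref{apparent}]
Choose a finitely generated subfield $K_0$ with all $\theta_l\in\Omega_{K_0/\kk}$, of transcendence degree $N=p+q$. Take $x_1,\dots,x_p\in K_0$ giving a basis of $\Omega_{K_0}/P$, and let $\xi_i$ be the dual derivations of $K_0$. By Theorem \ref{pos}, they commute and $\partial=\sum(\partial x_i)\xi_i$ on $K_0$.

Cover a projective model of $K_0$ by finitely many affine open sets. It suffices to treat those finite $v$ for which $\cO_v$ contains the ring $R=\kk[g_1,\dots,g_s]$ of one of them. Choose $h\in R\setminus\{0\}$ with $h\xi_iR\subset R$ for all $i$. Then $\xi^IR\subset h^{-2|I|}R$.

\smallskip
\emph{First step: moving the arc inside its leaf.} Write $K_v=\kappa((t))$ and fix $M>2\ord_th$. Let $x_i^+$ be the part of the series $x_i$ of order at least $M$. With new variables $u_1,\dots,u_p$, put $\tau_i=t^Mu_i-x_i^+$. Taylor's formula defines a ring homomorphism
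$$
\iota\colon R\to\kappa[u][[t]],\qquad\iota(g)=\sum_I(\xi^Ig)\,\tau^I/I!.
$$
The substitution $u_i=t^{-M}x_i^+$ recovers $g$. So $\iota$ is injective and extends to $K_0$, and the valuation $w=\ord_t\circ\,\iota$ satisfies $v\ge v(t)\,w$ on $R$.

Let $\delta$ be $d/dt$, or $\partial/\partial u_i$, or a derivation of $\kappa$ acting on the coefficients. For $g\in R$,
\begin{equation}\label{chain}
\delta\iota(g)=\sum_I\delta(\xi^Ig)\,\tau^I/I!+\sum_i\iota(\xi_ig)\,\delta\tau_i.
\end{equation}
For the first two kinds of $\delta$, this equals $\sum_i\iota(\xi_ig)\,\delta(x_i+\tau_i)$. Since $x_i+\tau_i$ is a Laurent polynomial in $t$, the field $\iota(K_0)$ lies in a finitely generated field stable under $d/dt$. Hurwitz's lemma thus applies to each $\iota(g_l)$, over $\kappa(u)$.

Let $\lambda$ be the finite list formed by the initial coefficients of these series and the coefficients of their equations \eqref{hurwitz}. These data determine the series, whose coefficients all lie in $\kk(\lambda)$. Up to isomorphism over $\kk$, there are only countably many such data. So only countably many valuations $w$ occur as $v$ varies.

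\smallskip
\emph{Second step: the residue field of $w$.} Let $R_d\subset R$ be the space of polynomials of degree at most $d$ in the $g_l$. Suppose that, for some $c>0$, the set of $v\in S$ with $v\ge cw$ on $R$ has positive measure. Then (N1) gives a constant $C$ with
\begin{equation}\label{linear}
w(g)\le Cd\qquad\text{for all $d\geq 1$ and all non-zero }g\in R_d.
\end{equation}
After discarding countably many null sets, we may therefore assume \eqref{linear} for the valuation $w$ attached to our $v$.

The dimension of $R_d$ grows like $d^N$. So for some $j\le Cd$, the coefficients of $t^j$ in the $\iota(g)$, with $g\in R_d$ and $w(g)\ge j$, form a $\kk$-space $V$ of dimension at least $c'd^{N-1}$, where $c'>0$ is independent of $d$. Ratios of non-zero elements of $V$ lie in the residue field $\kappa_w\subset\kk(\lambda)$ of $w$.

By induction from \eqref{hurwitz}, the $j$-th coefficient of $z$ has denominator dividing $\prod_{i\le j}a(i)^{\lfloor j/i\rfloor}$, with a numerator of degree $O(j\log(2j))$ in $\lambda$. Hence, after multiplication by one non-zero element, $V$ consists of polynomials in $\lambda$ of degree $O(d\log d)$. Let $e$ be the transcendence degree of $\kappa_w$. Restrict to a generic linear section of $\operatorname{Spec}\kk[\lambda]$ of dimension $e$, defined over an extension of $\kk$. This section dominates a model of $\kappa_w$, so a basis of $V$ remains linearly independent on it. Thus $\dim V=O((d\log d)^e)$, and $e\ge N-1$.

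\smallskip
\emph{Third step: the transverse derivations.} If $w$ is non-trivial, choose $N-1$ elements of $K_0$ with algebraically independent residues, and one element with positive valuation. If $w$ is trivial, choose $N$ algebraically independent elements. The leading terms show that their images under $\iota$ have a Jacobian matrix of rank $N$ with respect to $d/dt$, the $\partial/\partial u_i$ and the derivations of $\kappa$.

For the first two kinds, $\delta\circ\iota$ lies in the span of the $p$ maps $\iota\circ\xi_i$. So there are derivations $\delta_1,\dots,\delta_q$ of $\kappa$ for which the $\delta_j\circ\iota$ are independent modulo this span. By \eqref{chain}, a relation over $K_v$ between the $\delta_j|_{K_0}$ modulo the $\xi_i$ would give a relation between the $\delta_j\circ\iota$ modulo the $\iota\circ\xi_i$. Hence
$$
J=\det(\theta_l(\delta_j))\neq0.
$$
The $\delta_j$ preserve $\kappa[[t]]$, so $|J|_v\le|\omega|_v$. They commute with $\partial$, so $\partial J=\chi J$.
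\end{proof}

\subsection{End of the proof}

Let $f\colon\C\to\mathbb P^s$ be as in Theorem \ref{brody}, and let $\mathcal M$ be the closure of the set of its translates. It is compact, and carries a translation invariant probability measure $\mu$. By minimality, $\mu$ has full support.

Suppose that $s_1,s_2$ are linearly independent sections of an invertible subsheaf of a tensor power of $\Omega_Y^1$. Choose $\kk$ so that $Y\to\mathbb P^s$ and these sections are defined over it.

Satisfying a given differential equation is a closed invariant condition. So all $\phi\in\mathcal M$ satisfy the same equations, and define the same differential field $K\supset\kk(Y)$. Each $g\in K$ can be written $g(\phi)=Q_1(\phi)/Q_2(\phi)$. Here the $Q_i(\phi)$ are holomorphic sections of $\phi^*\cO(e)$ for some $e$, they depend continuously and equivariantly on $\phi$, and $Q_2(\phi)\not\equiv0$.

By compactness and Hurwitz's theorem on zeros, the number of zeros of $Q_2(\phi)$ in a unit disc is uniformly bounded. For the same reason, given $\eta>0$, the function $g(\phi)$ is uniformly bounded outside the discs of radius $\eta$ around these zeros. For small $\eta$, the components of the union of these discs have diameter less than $1$. Add to the disc $\mathbb D_R$ the components which meet its closure. We obtain a region between $\mathbb D_R$ and $\mathbb D_{R+1}$ whose boundary has length $O(R)$. Therefore, uniformly in $\phi$,
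\begin{equation}\label{res}
\text{the sum of the residues of $g(\phi)$ in this region is $O(R)$.}
\end{equation}

Let $S$ be the set of pairs $(\phi,z)$, with $z$ in the unit square, for which $v(g)=\ord_zg(\phi)$ is a non-trivial valuation. Let $\nu$ be the product of $\mu$ and the counting measure. These valuations are finite and satisfy (N2). Each function $v(g)$ is bounded and vanishes outside a set of finite measure. By invariance, the $\mu$-average of a sum over $z\in\mathbb D_R$ is $\pi R^2$ times the corresponding $\nu$-integral. So \eqref{res}, applied to $\partial g/g$, gives (N1), and $K$ is a Nevanlinna field.

Suppose that $P\ne0$. By Proposition \ref{apparent}, for almost every $\phi$, the residue of $\chi(\phi)$ at any point $z$ is at least $-\log|\omega|_v$, where $v=\ord_z$. Sum over the region in \eqref{res} and average over $\phi$. Since $\log^+|\omega|_v$ is integrable, we obtain
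$$
\pi R^2\deg P\le O(R).
$$
This contradicts $\deg P>0$. Hence $P=0$, and by \eqref{tensor} no line in a tensor power of $\Omega_{\kk(Y)}$ has positive degree.

Now $|s_1|_v\le1$ and $|s_2|_v\le1$ for all $v$, because these sections are regular. With $g=s_2/s_1$, the line $Ks_1$ thus has degree at least $\int\log^+|g|_v\,d\nu$. The function $g(f)$ is non-constant, so it takes some value $c\in\kk$ at a point where $Q_2(f)\ne0$. The same holds for all $\phi$ near $f$. So $v(g-c)>0$ on a set of positive measure, and by (N1) the last integral is positive. This contradiction proves the theorem.\qed

\begin{proof}[Proof of Corollary \ref{lang}]
The closure of the translates of a non-degenerate Brody curve contains a minimal set, whose members are non-constant. By Theorem \ref{brody}, their Zariski closure is not of general type. This proves the first assertion.

If $X$ is not hyperbolic, Brody's lemma gives a non-constant Brody curve $f$. Under the curvature assumption, $\log|f'|$ is subharmonic and bounded above, hence constant. So $f$ is non-degenerate, which we have just excluded.
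\end{proof}

\end{document}
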